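# A Paley–Wiener description of orthogonal polynomials on random spectra: Applications to the ramp, peak and plateau of Krylov complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simulations indicate that the Krylov (spread) complexity of a thermofield double state follows a universal curve. The curve overshoots its late-time plateau when the energy levels repel, and does not when they are independent. We prove these statements. The main step is a local limit theorem for the projection onto polynomials of degree $sN$ on a spectrum of $N$ points. The limit is the projection onto band-limited functions sampled on the limiting point process, and its bandwidth is the density of a constrained equilibrium measure.

This gives a variational formula for the complexity at times of order $N$, at every fixed temperature. As a case study, we show that all Wigner matrices of a given symmetry class have the same deterministic limiting curve, with a linear ramp, a peak and a plateau. For $\mathrm{Sine}_\beta$ statistics the curve determines $\beta$ and crosses its plateau at least $\lceil\beta/2\rceil$ times. For independent, identically distributed levels the mean complexity never exceeds its plateau, for any $N$.

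## 1. Introduction

We study the Krylov complexity of a quantum system with $N$ energy levels at times comparable to the inverse level spacing. Let $H=\operatorname{diag}(\lambda_1,\dots,\lambda_N)$, let $w:\mathbb R\to(0,\infty)$ be continuous, and put
$$
w_j=\frac{w(\lambda_j)}{\sum_i w(\lambda_i)},\qquad \psi=(\sqrt{w_j})_{j=1}^N .
$$
The choice $w(\lambda)=e^{-b\lambda}$ describes the thermofield double state at inverse temperature $b$. The Lanczos algorithm applied to $(H,\psi)$ produces orthonormal vectors $\mathbf q_0=\psi,\mathbf q_1,\dots$. Let $P_n$ be the orthogonal projection onto
$$
\operatorname{span}\{\psi,H\psi,\dots,H^{n-1}\psi\}=\{(\sqrt{w_j}\,q(\lambda_j))_j:\deg q<n\}.
$$
Its matrix is the weighted Christoffel–Darboux kernel of the measure $\sum_j w_j\delta_{\lambda_j}$. The *Krylov complexity*, or spread complexity, of Balasubramanian, Caputa, Magan and Wu [4] is
$$
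C_N(t)=\sum_{n\ge0}n\,|\langle\mathbf q_n,e^{-itH}\psi\rangle|^2=\sum_{n=1}^N\|(I-P_n)e^{-itH}\psi\|^2. \tag{1.1}
$$
If the levels are distinct, its long-time average is
$$
\overline C_N=\sum_{n=1}^N\sum_{j=1}^Nw_j\,(1-P_n(j,j)), \tag{1.2}
$$
which equals $(N-1)/2$ when $w\equiv1$. We write $c_N(\tau)=C_N(N\tau)/N$.

The simulations in [4, 12] suggest the following picture.

1. The curve $c_N$ has a limit that depends on the spectrum only through the density of states and the local statistics.
2. For random matrices the limit grows linearly, rises above its plateau, and comes back to it.
3. For independent levels there is no such peak.
4. The late-time behavior distinguishes the Dyson classes.

On this basis the peak has been proposed as an order parameter for quantum chaos [2], and the descent from it has been interpreted as the shrinking of a wormhole [5]. To our knowledge, none of the four statements has been proved for large $N$. We prove all four. Sections 1.1 and 1.2 discuss earlier work, and Section 1.3 describes the results.

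### 1.1. Discrete orthogonal polynomials at the scale of the node spacing

At times of order $N$, the sum (1.1) involves polynomials whose degree is a fixed fraction of the number of nodes. Their zero distribution is governed by the constrained equilibrium problem of Rakhmanov [22] and Dragnev and Saff [10], which Kuijlaars [15] applied to the Lanczos algorithm. That theory sees only the density of the nodes, so it cannot distinguish repelling levels from independent ones.

Baik, Kriecherbauer, McLaughlin and Miller [3] obtained local asymptotics, including the discrete sine kernel, for nodes given by an analytic quantization rule. Such nodes are locally a lattice. For a fixed measure, Lubinsky [17] related local limits of the kernel to de Branges and Paley–Wiener spaces. For $\beta$-ensembles with Dirichlet weights the recurrence coefficients are independent, and operator limits are available [25]. The weights in (1.1) are not of that kind.

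For a random spectrum the nodes remain irregular in the local limit, and the limiting kernel depends on all of them. We identify it without finding asymptotics of any individual orthogonal polynomial. First we construct polynomials that approximate a given band-limited function on the spectrum. This uses the standard device of discretizing the Riesz measure of a subharmonic function (see [23]). Then a comparison of traces, in the spirit of Landau [16], shows that these polynomials account for the whole range of $P_n$.

### 1.2. Related work on Krylov complexity

Erdmenger, Jian and Xian [12] analyzed the peak in a continuum approximation and attributed it to spectral rigidity. Exact ensemble averages are known for two levels [8] and three levels [20]. In [8] the peak is attributed to level repulsion. A formula for the linear growth rate in infinite-dimensional systems appears in [9].

The closest work is that of Basu, Das and Madlala [6]; see also Erdmenger, Huh, Jeong and Pedraza [11]. They observe numerically that $\sum_n(I-P_n)$ is nearly banded in the energy basis. In [6] this matrix is then replaced by the corresponding matrix for equally spaced levels. The replacement is stated as an approximate hypothesis and is motivated by the constrained equilibrium problem. It leads to an approximate formula in which short-range correlations produce the peak and Poisson statistics do not. We determine the exact limit of this matrix and prove both conclusions without the hypothesis.

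### 1.3. Overview of the main results

Suppose that the levels have limiting density $\rho$ and converge locally to a stationary point process $\Lambda$ of intensity one. Let $\sigma_s\le\rho$ be the constrained equilibrium density of mass $s$. Theorem 2.2 says that, near a typical energy $E$, the matrix $P_{\lceil sN\rceil}$ converges to the projection in $\ell^2(\Lambda)$ onto functions of bandwidth $\pi\sigma_s(E)/\rho(E)$.

Theorem 3.1 deduces that $c_N$ converges to
$$
c(\tau)=\frac{1}{\int w\rho}\int_0^1\!\!\int w(E)\rho(E)\,\mathcal E\!\left(\frac{\sigma_s(E)}{\rho(E)},\frac{\tau}{\rho(E)}\right)dE\,ds .
$$
Here $\mathcal E(\theta,k)$ is the least mean square error per point in approximating $e^{-ikx}$ on $\Lambda$ by functions of bandwidth $\pi\theta$. Theorem 3.2 describes the shape of $c$. The ramp and the plateau do not depend on $\Lambda$. A peak occurs whenever the pair correlation function vanishes at the origin, and no long-range rigidity is needed.

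Section 4 treats random matrices and independent levels. Theorem 4.2 rules out a peak for independent levels at every $N$. Theorem 4.3 shows that, for $\mathrm{Sine}_\beta$ statistics, the plateau minus the curve is a derivative of order $\beta$ of a nonzero finite positive measure. Corollary 4.4 collects the conclusions for Wigner matrices.

Some finer questions remain open. We have no closed form for $\mathcal E$ when $\Lambda=\mathrm{Sine}_\beta$. We do not prove that the descent from the peak is monotone, or that the height of the peak increases with $\beta$.

**Conventions.** Constants $C$ may change from line to line. We write $|A|$ for the cardinality of a discrete set and for the Lebesgue measure of other sets. The Fourier transform of a measure is $\widehat\gamma(k)=\int e^{ikr}\gamma(dr)$. Point configurations carry the vague topology, and $\Rightarrow$ denotes convergence in law. The Fejér kernel is $\phi_L(k)=(1-\cos Lk)/(\pi Lk^2)$, so that $\widehat\phi_L(r)=(1-|r|/L)_+$.

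## 2. Polynomial projections and their local limits

### 2.1. Band-limited functions on a point process

**Definition 1.** A stationary simple point process $\Lambda$ on $\mathbb R$ is *admissible* if $n_L=|\Lambda\cap[0,L]|$ satisfies $\mathbb En_1^2<\infty$ and
$$
\delta_L:=\mathbb E|n_L/L-1|\to0\qquad(L\to\infty).
$$

The pair correlation measure of $\Lambda$ is
$$
\alpha(B)=\mathbb E\sum_{x\in\Lambda\cap[0,1]}\ \sum_{y\in\Lambda\setminus\{x\}}\mathbf 1_B(y-x).
$$
By the Cauchy–Schwarz inequality, $\sup_r\alpha([r,r+1])<\infty$.

Let $\mathcal B_\theta$ be the space of functions whose Fourier transform lies in $C_c^\infty(-\pi\theta,\pi\theta)$. Almost surely $\sum_{x\in\Lambda}(1+x^2)^{-1}<\infty$, so these functions restrict to elements of $\ell^2(\Lambda)$. We denote by $\Pi_\theta$ the orthogonal projection onto the closure of the restrictions.

For each rational $\theta>0$, choose a countable set of real functions in $\mathcal B_\theta$ whose span is dense for the norm $\sup_x(1+x^2)^{1/2}|F(x)|$. Let $\mathcal D$ be the union of these sets. Then $\Pi_\theta$ is the strong limit of the projections onto the first $m$ elements of $\mathcal D\cap\mathcal B_\theta$. In particular its matrix is real and measurable in $(\theta,\Lambda)$. The construction of $\Pi_\theta$ commutes with translations of $\Lambda$. Set
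$$
d(\theta)=\mathbb E\sum_{x\in\Lambda\cap[0,1]}\Pi_\theta(x,x),\qquad
\gamma_\theta(B)=\mathbb E\sum_{x\in\Lambda\cap[0,1]}\ \sum_{y\ne x}\Pi_\theta(x,y)\mathbf 1_B(y-x). \tag{2.1}
$$
The signed measure $\gamma_\theta$ is even, and $|\gamma_\theta|\le\alpha$.

**Lemma 2.1.** *If $\Lambda$ is admissible and $0<\theta\le1$, then $d(\theta)\ge\theta$. In particular $\Pi_1=I$.*

*Proof.* We use the Beurling–Kahane interpolation theorem (see [21]). It states that if $A\subset\mathbb R$ is uniformly separated and
$$
\lim_{r\to\infty}\ \sup_x\frac{|A\cap[x,x+r]|}{r}<\theta'',
$$
then every $v\in\ell^2(A)$ is the restriction of some $f\in L^2(\mathbb R)$ with spectrum in $[-\pi\theta'',\pi\theta'']$ and $\|f\|_2\le C\|v\|$.

Fix $0<\theta'<\theta''<\theta$ and $\eta,M>0$. Discard the points of $\Lambda$ that have another point within distance $\eta$. From each block $[mM,(m+1)M)$, $m\in\mathbb Z$, keep the leftmost $\lfloor\theta'M\rfloor$ remaining points, or all of them if there are fewer. The resulting set $A$ satisfies the hypotheses of the interpolation theorem.

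For $x\in A$, let $f_x$ interpolate the unit vector at $x$. These functions are uniformly bounded. Put $F_x=f_x\,\chi(\cdot-x)$, where $\chi\in\mathcal B_{\theta-\theta''}$ and $\chi(0)=1$. Then
$$
F_x\in\mathcal B_\theta,\qquad F_x(y)=\delta_{xy}\ \ (y\in A),\qquad |F_x(y)|\le C(1+|x-y|)^{-2}\ \ (y\in\mathbb R),
$$
where $C$ may depend on the realization but not on $x$.

Let $A_L=A\cap[0,L)$, and let $\mathbf F:\mathbb C^{A_L}\to\ell^2(\Lambda)$ have columns $F_x$. Then $\mathbf F^*\mathbf F\ge I$. The projection $\mathbf F(\mathbf F^*\mathbf F)^{-1}\mathbf F^*$ has trace $|A_L|$ and is bounded above by both $\Pi_\theta$ and $\mathbf F\mathbf F^*$. Using the first bound inside $[0,L)$ and the second outside gives
$$
\sum_{y\in\Lambda\cap[0,L)}\Pi_\theta(y,y)\ge|A_L|-C^2J_L,\qquad
J_L=\sum_{x\in\Lambda\cap[0,L)}\ \sum_{y\in\Lambda\setminus[0,L)}(1+|x-y|)^{-4}.
$$
Since $\mathbb EJ_L\le\int|r|(1+|r|)^{-4}\alpha(dr)<\infty$, we have $J_L/L\to0$ almost surely along $L=Mk^2$, $k\in\mathbb N$. Hence $L^{-1}\big(|A_L|-\sum_{y\in\Lambda\cap[0,L)}\Pi_\theta(y,y)\big)_+$, which is at most one, tends to zero in mean along this sequence. Therefore
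$$
d(\theta)\ge\frac{\mathbb E|A_M|}{M}\ge\frac{\mathbb E\min(\lfloor\theta'M\rfloor,n_M)}{M}-\alpha([-\eta,\eta]).
$$
Let $\eta\to0$, then $M\to\infty$, then $\theta'\to\theta$. ∎

### 2.2. The constrained equilibrium measure and the local limit

**Assumption 1.** There are a bounded probability density $\rho$ on an interval $[-R,R]$ and an admissible process $\Lambda$ with the following properties.

1. *Global law.* $\mathbb P(\max_j|\lambda_j|\le R)\to1$, and $N^{-1}\sum_j\delta_{\lambda_j}\to\rho(E)\,dE$ weakly in probability.
2. *Local statistics.* If $U$ is uniform on $\Omega=\{\rho>0\}$ and independent of the levels and of $\Lambda$, then
$$
\big(U,\{N(\lambda_j-U)\}_j\big)\Rightarrow\big(U,\Lambda/\rho(U)\big).
$$

Part (2) holds if $\{N\rho(E)(\lambda_j-E)\}_j\Rightarrow\Lambda$ for almost every $E\in\Omega$. We assume no rate of convergence, no rigidity and no regularity of $\rho$. The support of $\rho$ may be disconnected.

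For $0<s<1$ there is a unique density $\sigma_s$ that minimizes
$$
\iint\log\frac1{|x-y|}\,\sigma(x)\sigma(y)\,dx\,dy\qquad\text{subject to}\quad0\le\sigma\le\rho,\quad\int\sigma=s.
$$
By [22, 10], it is characterized among such densities by the existence of a constant $\ell_s$ for which the continuous function $V_s(z)=\int\log|z-x|\,\sigma_s(x)\,dx-\ell_s$ satisfies
$$
V_s\ge0\ \text{ on }\operatorname{supp}\sigma_s,\qquad V_s\le0\ \text{ on }\operatorname{supp}(\rho-\sigma_s). \tag{2.2}
$$
The minimum principle gives $V_s\ge0$ on $\mathbb C$. The open set $S_s=\{x\in\mathbb R:V_s(x)>0\}$ is called *saturated*, because $\sigma_s=\rho$ almost everywhere on it. Uniqueness makes $s\mapsto\sigma_s$ weakly continuous, so we may take $\sigma_s(E)$ jointly measurable. We put
$$
\theta_s(E)=\sigma_s(E)/\rho(E)\in[0,1].
$$

Label the rescaled levels $N(\lambda_j-U)$ as $\dots\le x_0\le0<x_1\le\cdots$, and use the same labels for the rows and columns of $P_n$. Label the points of $\Lambda$ in the same way. Each fixed label is in use with probability tending to one.

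**Theorem 2.2.** *Suppose Assumption 1 holds and $n/N\to s\in(0,1)$. Then, in the sense of finite-dimensional distributions,*
$$
\big(U,\ (x_i)_i,\ (P_n(i,j))_{i,j}\big)\Rightarrow\big(U,\ \Lambda/\rho(U),\ \Pi_{\theta_s(U)}\big).
$$
*Moreover, $d(\theta_s(E))=\theta_s(E)$ for almost every $E\in\Omega$.*

*Proof.* See Appendix A. ∎

**Remark 2.1.** The limit is a function of $(U,\Lambda)$, so the convergence holds jointly for finitely many $s$. Since $P_n$ increases with $n$, Riemann sums then show that $N^{-1}\sum_{n\le N}(I-P_n)$ converges locally to $\int_0^1(I-\Pi_{\theta_s(U)})\,ds$. This is the exact limit of the matrix studied in [6, 11]. When $\Lambda$ is a randomly shifted copy of $\mathbb Z$, the matrix $\Pi_\theta$ is the discrete sine kernel.

## 3. Dynamical applications: Asymptotic formulae for Krylov complexity

### 3.1. The limiting curve

Define
$$
\mathcal E_L(\theta,k)=\frac1L\,\mathbb E\inf_{F\in\mathcal B_\theta}\sum_{x\in\Lambda}\big|\mathbf 1_{[0,L]}(x)e^{-ikx}-F(x)\big|^2\in[0,1].
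$$
The infimum equals $\|(I-\Pi_\theta)\mathbf 1_{[0,L]}e^{-ik\cdot}\|^2$. Expanding this quadratic form and using stationarity gives
$$
\mathcal E_L(\theta,k)=1-d(\theta)-\int(1-|r|/L)_+\,e^{ikr}\gamma_\theta(dr). \tag{3.1}
$$
Letting $L\to\infty$ shows that the distribution $1-d(\theta)-\widehat\gamma_\theta$ is an even function $\mathcal E(\theta,\cdot)$ with values in $[0,1]$, and that $\mathcal E_L=\phi_L*\mathcal E$. In particular $\mathcal E_L(\theta,k)\to\mathcal E(\theta,k)$ for almost every $k$. We use the jointly measurable version given by the upper limit along integers $L$. Write $\bar w=w/\int w\rho$.

**Theorem 3.1.** *Suppose Assumption 1 holds. Then $\mathbb Ec_N$ converges locally uniformly to an even $2R$-Lipschitz function $c$ with $c(0)=0$. For almost every $\tau$,*
$$
c(\tau)=\int_0^1\!\!\int_\Omega\bar w(E)\rho(E)\,\mathcal E\big(\theta_s(E),\tau/\rho(E)\big)\,dE\,ds. \tag{3.2}
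$$
*If $\Lambda$ is ergodic, then $c_N\to c$ locally uniformly in probability.*

*Proof.* See Appendix B.1. ∎

### 3.2. The ramp, the peak and the plateau

The following two quantities depend only on $\rho$ and $w$:
$$
c_0(\tau)=\int_\Omega\bar w\rho\ \big|\{s:\sigma_s(E)<\min(\rho(E),\tau/\pi)\}\big|\,dE,\qquad
c_\infty=\int_0^1\!\!\int_\Omega\bar w\,(\rho-\sigma_s)\,dE\,ds.
$$
We have $c_\infty>0$, and $c_\infty=1/2$ when $w\equiv1$. By (3.1), (3.2) and the last statement of Theorem 2.2,
$$
c_\infty-c=\widehat G,\qquad G(B)=\int_0^1\!\!\int_\Omega\bar w(E)\rho(E)\,\gamma_{\theta_s(E)}\big(\rho(E)B\big)\,dE\,ds, \tag{3.3}
$$
as tempered distributions. The signed measure $G$ satisfies
$$
|G|([-\delta,\delta])\le\alpha\big([-\|\rho\|_\infty\delta,\|\rho\|_\infty\delta]\big), \tag{3.4}
$$
and it is absolutely continuous if $\alpha$ is.

**Theorem 3.2.** *Suppose Assumption 1 holds.*

1. *(Ramp) We have $c\le c_0$ on $(0,\infty)$, and $c(\tau)=c_0(\tau)+o(\tau)$ as $\tau\downarrow0$.*
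2. *(Peak) If $\alpha([-\delta,\delta])=o(\delta)$ as $\delta\downarrow0$, then $\sup c>c_\infty$. More generally, if $\alpha([-\delta,\delta])=o(\delta^{2m+1})$ for an integer $m\ge0$, then $c-c_\infty$ changes sign at least $m+1$ times on $(0,\infty)$.*
3. *(Plateau) If $\alpha$ is absolutely continuous, then $c(\tau)\to c_\infty$ as $\tau\to\infty$.*

*Proof.* See Appendix B.2. ∎

**Remark 3.1.** Part (2) uses only short-range repulsion. For example, it applies to the renewal process with gap density $4re^{-2r}$, whose number variance grows linearly. A peak therefore does not imply spectral rigidity.

## 4. Case study: Independent levels and random matrices

### 4.1. Independent levels

Given a continuous map $\mathbf f:\mathbb R\to\mathbb R^m$ and points $x_j$ with $\sum_j|\mathbf f(x_j)|^2<\infty$, define the regularized projection
$$
A^{\mathbf f}(j,k)=\mathbf f(x_j)^T\Big(I+\sum_i\mathbf f(x_i)\mathbf f(x_i)^T\Big)^{-1}\mathbf f(x_k).
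$$
We have $0\le A^{\mathbf f}\le I$. As $M\to\infty$, the matrix $A^{M\mathbf f}$ converges to the projection onto the span of the components of $\mathbf f$.

**Lemma 4.1.** *Fix $j\ne k$ and all points other than $x_j$ and $x_k$. Then $A^{\mathbf f}(j,k)$ is a bounded, continuous, positive definite kernel in $(x_j,x_k)$.*

*Proof.* Put
$$
K(x,y)=\mathbf f(x)^T\Big(I+\sum_{i\ne j,k}\mathbf f(x_i)\mathbf f(x_i)^T\Big)^{-1}\mathbf f(y),
$$
and let $\mathbf K$ be the $2\times2$ matrix of its values at $x=x_j$, $y=x_k$. By the Woodbury identity, the corresponding block of $A^{\mathbf f}$ is $I-(I+\mathbf K)^{-1}$. Thus
$$
A^{\mathbf f}(j,k)=\frac{K(x,y)}{(1+K(x,x))(1+K(y,y))-K(x,y)^2}
=\sum_{p\ge0}\frac{K(x,y)^{2p+1}}{(1+K(x,x))^{p+1}(1+K(y,y))^{p+1}}.
$$
The series converges because $K(x,y)^2\le K(x,x)K(y,y)$. Each term is positive definite by the Schur product theorem. ∎

**Theorem 4.2.** *Let $\lambda_1,\dots,\lambda_N$ be independent, with a common law that has no atoms. Then, for every $N$, $t$ and $w$,*
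$$
\mathbb E\,C_N(t)\le\mathbb E\,\overline C_N.
$$
*In particular, $\mathbb E\,C_N(t)\le(N-1)/2$ when $w\equiv1$.*

*Proof.* By (1.1) and (1.2),
$$
\overline C_N-C_N(t)=\sum_{n=1}^N\sum_{j\ne k}\sqrt{w_jw_k}\,e^{it(\lambda_j-\lambda_k)}P_n(j,k).
$$
Here $P_n=\lim_{M\to\infty}A^{M\mathbf f}$ with $\mathbf f(\lambda)=\sqrt{w(\lambda)}\,(1,\lambda,\dots,\lambda^{n-1})^T$. Condition on the levels other than $\lambda_j$ and $\lambda_k$. Then $A^{M\mathbf f}(j,k)$, $e^{it(\lambda_j-\lambda_k)}$ and
$$
\sqrt{w_jw_k}=\int_0^\infty\sqrt{w(\lambda_j)w(\lambda_k)}\;e^{-u\sum_iw(\lambda_i)}\,du
$$
are bounded, continuous, positive definite kernels in $(\lambda_j,\lambda_k)$. So is their product. Such a kernel has nonnegative expectation at two independent points with the same law. Let $M\to\infty$ and sum. ∎

### 4.2. The Dyson index

For $\beta>0$, let $\mathrm{Sine}_\beta$ be the bulk limit of the circular $\beta$-ensemble [14], scaled to have intensity one. It is also the bulk limit of the Gaussian $\beta$-ensemble [24, 19]. It is stationary and simple, and $\operatorname{Var}n_L\le C\log(2+L)$ by [18, Theorem 1]. Hence it is admissible. It is tail trivial by [1, Theorem 1.1], and therefore ergodic. We use ergodicity only to pass from convergence of the mean to convergence in probability. We let $\mathrm{Sine}_0$ denote the Poisson process.

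**Theorem 4.3.** *Suppose Assumption 1 holds with $\Lambda=\mathrm{Sine}_\beta$, $\beta\ge0$. Then $c(\tau)\to c_\infty$ as $\tau\to\infty$, and the measure in (3.3) has the form*
$$
G(dr)=|r|^\beta\,\Psi(r)\,dr,
$$
*where $\Psi$ is continuous and positive definite with $\Psi(0)>0$. Moreover:*

1. *If $\beta=0$, then $c\le c_\infty$ everywhere.*
2. *If $\beta>0$, then $c-c_\infty$ changes sign at least $\lceil\beta/2\rceil$ times on $(0,\infty)$.*
3. *The limit*
$$
\lim_{T\to\infty}T^\beta\int_{\mathbb R}\big(c_\infty-c(\tau)\big)e^{-\tau^2/2T^2}\,d\tau
$$
*exists and lies in $(0,\infty)$. In particular, the function $c$ determines $\beta$ without knowledge of $\rho$ or $w$.*

*Proof.* See Appendix C. ∎

**Remark 4.1.** For $\beta>0$, part (3) says that the regularized areas above and below the plateau cancel exactly. For $\beta>2$, which includes the symplectic class, part (2) says that the curve must fall below the plateau again after rising above it.

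### 4.3. Wigner matrices

A *Wigner matrix* is a real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrix whose entries on and above the diagonal are independent and centered, with variance $1/N$. We require every moment of $\sqrt N$ times an entry to be bounded uniformly. In the complex case, the real and imaginary parts of each off-diagonal entry are independent with equal variance. Let $\mathcal E_\beta$ denote the function $\mathcal E$ for $\mathrm{Sine}_\beta$, and let $\rho(E)=\frac1{2\pi}\sqrt{(4-E^2)_+}$.

**Corollary 4.4.** *Let the levels be the eigenvalues of a Wigner matrix, or a Gaussian $\beta$-ensemble with $\beta>0$ and limiting density $\rho$. Then $c_N$ converges locally uniformly in probability to the continuous function given almost everywhere by*
$$
c(\tau)=\int_{-2}^2\bar w(E)\rho(E)\Big(1-\frac{E^2}4\Big)\int_0^12(1-\theta)\,\mathcal E_\beta\Big(\theta,\frac\tau{\rho(E)}\Big)\,d\theta\,dE.
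$$
*It satisfies*
$$
\lim_{\tau\downarrow0}\frac{c(\tau)}\tau=\int\bar w\rho\,\sqrt{4-E^2}\,dE,\qquad
\max_\tau c(\tau)>\lim_{\tau\to\infty}c(\tau)=\frac23\int\bar w\rho\,\Big(1-\frac{E^2}4\Big)dE.
$$
*For $w\equiv1$ the initial slope is $16/(3\pi)$ and the plateau is $1/2$.*

*Proof.* Part (1) of Assumption 1, with $R=3$, is the semicircle law together with convergence of the extreme eigenvalues. For Wigner matrices, the rescaled correlation functions at each $E\in(-2,2)$ converge to those of $\mathrm{Sine}_\beta$ [7]. For $\beta=1,2$ these determine the process, so part (2) holds. For Gaussian $\beta$-ensembles, part (2) follows from [24, 19].

The density $\frac1{2\pi}\sqrt{(4t-E^2)_+}$ has mass $t$. Its potential, with kernel $\log|x-y|$, equals $E^2/4$ plus a constant on its support and is smaller than that elsewhere on $\mathbb R$. So (2.2) gives
$$
\sigma_s(E)=\rho(E)-\frac1{2\pi}\sqrt{(4(1-s)-E^2)_+}.
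$$
Thus $\theta_s(E)=1$ for $s\ge1-E^2/4$. For smaller $s$, we have $s=(1-E^2/4)\,\theta(2-\theta)$ with $\theta=\theta_s(E)$. Substitute this in (3.2) and in the definitions of $c_0$ and $c_\infty$, noting that $\mathcal E(1,\cdot)=0$ by Lemma 2.1. The remaining claims follow from Theorems 3.2 and 4.3. ∎

**Remark 4.2.** The results also apply to the unfolded spectra of [6, 11], for which $\rho=1$ on $[-\frac12,\frac12]$. In that case $s=\sqrt{1-4E^2}\,\sin(\pi\theta_s(E)/2)$ off the saturated set [22]. For $w\equiv1$ this gives
$$
c(\tau)=\frac{\pi^2}8\int_0^1\mathcal E(\theta,\tau)\cos\frac{\pi\theta}2\,d\theta.
$$
For equally spaced levels, $\mathcal E(\theta,k)=\mathbf 1\{\operatorname{dist}(k,2\pi\mathbb Z)>\pi\theta\}$, so $c(\tau)=\frac\pi4|\sin(\tau/2)|$. This agrees with the formula of [6] in the case where its hypothesis is exact.

## Appendix A. Polynomial approximation on the spectrum: Proof of Theorem 2.2

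We fix $s$ and drop it from $\sigma_s$, $V_s$, $\ell_s$ and $S_s$. In Sections A.1 and A.2 the levels are deterministic. They lie in $[-R,R]$, and their empirical measures converge to $\rho$ as $N\to\infty$ along some sequence.

We use a standard fact [23]. Suppose the zeros of monic polynomials $Q_N$ lie in a fixed compact set, and $N^{-1}$ times their counting measure converges weakly to $\nu$. Then, for every compact set $K$,
$$
\limsup_{N\to\infty}\ \max_K\frac1N\log|Q_N|\le\max_{z\in K}\int\log|z-\zeta|\,\nu(d\zeta). \tag{A.1}
$$
On an open set free of zeros, $N^{-1}\log|Q_N|$ converges to this potential locally uniformly.

### A.1. The unsaturated region

**Lemma A.1.** *There is a null set, depending only on $\sigma$, such that the following holds for every $E\in\mathbb R\setminus S$ outside it. For each real $\kappa$ with $|\kappa|<\pi\sigma(E)$, there are polynomials $Q_N$ of degree at most $sN+o(N)$ such that*
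$$
\max_j|Q_N(\lambda_j)|\le1\ \text{ for large }N,\qquad Q_N(E+x/N)\to e^{i\kappa x}\ \text{ locally uniformly in }x.
$$

*Proof.* **Step 1: A lower bound on a rectangle.** Let $m(z)=\int\sigma(u)(u-z)^{-1}du$ be the Stieltjes transform of $\sigma$. Then
$$
V(x+iy)=V(x)+\int_0^{|y|}\operatorname{Im}m(x+iv)\,dv, \tag{A.2}
$$
and $\operatorname{Im}m(x+iv)\to\pi\sigma(x)$ as $v\downarrow0$ for almost every $x$. For rational $a,y_0>0$, put
$$
X_{a,y_0}=\{x\in\mathbb R:\operatorname{Im}m(x+iv)\ge a\text{ for all }0<v\le y_0\}.
$$
All but countably many points of a subset of $\mathbb R$ are two-sided limit points of it. We discard these exceptional points for every pair $(a,y_0)$, together with the points where the boundary limit fails.

Choose a rational $a\in(|\kappa|,\pi\sigma(E))$ and a rational $y_0$ with $E\in X_{a,y_0}$. Write $a=|\kappa|+3\eta$. By (A.2), $V(E\pm iy_0)\ge ay_0$. Choose $E_-<E<E_+$ in $X_{a,y_0}$ so close to $E$ that $V(x\pm iy_0)\ge(a-\eta)y_0$ for $x\in[E_-,E_+]$. Let $D=[E_-,E_+]\times[-y_0,y_0]$. Using (A.2) and $V\ge0$ on the vertical sides, we get
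$$
V(x+iy)\ge(|\kappa|+2\eta)|y|\qquad\text{on }\partial D.
$$

**Step 2: Modify the potential.** Put $\mu=\eta/y_0$ and
$$
h(z)=\delta+\operatorname{Re}\big[i\kappa(z-E)-\mu(z-E)^2\big].
$$
On $\partial D$ we have $V-h\ge\eta|y|+\mu(x-E)^2-\delta$. Fix $\delta>0$ so small that the right side is positive on $\partial D$. This also makes $h$ negative on $\mathbb R\setminus D$.

Let $W=\max(V,h)$ on $D$ and $W=V$ elsewhere. Then $W$ is continuous and subharmonic, and $W=\max(V,h)$ on all of $\mathbb R$. Since $W=V$ near infinity, its Riesz measure $\nu$ has compact support and mass $s$, and
$$
W(z)=\int\log|z-\zeta|\,\nu(d\zeta)-\ell.
$$
Since $V(E)=0<\delta=h(E)$, there is a disc $\Delta=\{|z-E|<2r\}\subset D$ on which $h>V$. On this disc $W=h$ and $\nu=0$.

Let $O=\{x\in\mathbb R:V(x)>\max(h(x),0)\}$. This is an open subset of $S$ that does not meet $\Delta$. We have $W=V$ in a complex neighborhood of $O$, so $\nu=\sigma=\rho$ on $O$. The compact set
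$$
\{x\in[-R,R]:|x-E|\ge r,\ W(x)\ge\delta\}
$$
lies in $O$, because $h<\delta$ on it. Choose a finite union $J\subset O$ of compact intervals whose interior contains this set. Then
$$
W<\delta=W(E)\quad\text{on the compact set }K=\{x\in[-R,R]\setminus\operatorname{int}J:|x-E|\ge r\}. \tag{A.3}
$$

**Step 3: Discretize.** Let $Q_N^0$ be a monic polynomial whose zeros are the levels in $J$, together with points of $\operatorname{supp}(\nu-\rho\mathbf 1_J)$. Choose the latter so that $N^{-1}$ times the counting measure of all the zeros converges to $\nu$. The degree is $sN+o(N)$, and there are no zeros in $\Delta$. Therefore
$$
u_N(z):=\frac1N\log\frac{Q_N^0(z)}{Q_N^0(E)}\to i\kappa(z-E)-\mu(z-E)^2
$$
locally uniformly in $\Delta$, where the branch is fixed by $u_N(E)=0$. In particular $b_N:=\operatorname{Re}u_N'(E)\to0$.

To remove this slope, put $p_N=\lceil N|b_N|^{1/2}\rceil+1=o(N)$ and
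$$
Q_N(z)=\frac{Q_N^0(z)}{Q_N^0(E)}\Big(1-\frac{Nb_N}{p_N}(z-E)\Big)^{p_N}.
$$
The logarithm of the last factor, divided by $N$, tends to zero uniformly on compact sets and has derivative $-b_N$ at $E$. Hence $\log Q_N(E+x/N)\to i\kappa x$ locally uniformly.

On the real line, $N^{-1}\log|Q_N|$ and its first derivative vanish at $E$. Its second derivative tends to $-2\mu$ uniformly on $[E-r,E+r]$. So $|Q_N|\le1$ on that interval for large $N$. The same bound holds on $K$ by (A.1) and (A.3). Every remaining level lies in $J$ and is a zero of $Q_N$. ∎

**Lemma A.2.** *Let $E\in[-R,R]$ be as in Lemma A.1, and let $F\in\mathcal B_{\sigma(E)}$ and $\varepsilon>0$. For large $N$ there are polynomials $q_N$ of degree less than $(s+\varepsilon)N$ such that, with $\xi_j=N(\lambda_j-E)$,*
$$
\max_j\,(1+\xi_j^2)\,\Big|\sqrt{w(\lambda_j)/w(E)}\;q_N(\lambda_j)-F(\xi_j)\Big|^2\to0.
$$

*Proof.* By a partition of unity on the Fourier side, we may assume that $F(x)=e^{i\kappa x}F_0(x)$, where $|\kappa|<\pi\sigma(E)$ and $\widehat F_0\in C_c^\infty(-\varepsilon/4R,\varepsilon/4R)$. Write $\lambda=2R\cos\varphi$ and $E=2R\cos\varphi_0$. The interval $[-R,R]$ corresponds to $\varphi\in[\pi/3,2\pi/3]$. By Poisson summation,
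$$
T_N(\varphi)=\sum_{p\in\mathbb Z}F_0\big(-2RN\sin\varphi_0\,(\varphi-\varphi_0+2\pi p)\big)
$$
is a trigonometric polynomial of degree at most $\varepsilon N/2$. Hence $g_N(\lambda)=T_N(\varphi)+T_N(-\varphi)$ is an algebraic polynomial of degree at most $\varepsilon N/2$.

On $[-R,R]$, the terms of $g_N$ other than the $p=0$ term of $T_N(\varphi)$ contribute $O(N^{-2})$. Thus $|g_N(E+x/N)|\le C(1+x^2)^{-1}$ there, and $g_N(E+x/N)\to F_0(x)$ locally uniformly. Take $q_N=Q_Ng_N$. Local uniform convergence handles bounded $\xi_j$. The bound $|q_N(\lambda_j)|+|F(\xi_j)|\le C(1+\xi_j^2)^{-1}$ handles large $\xi_j$. ∎

### A.2. The saturated region

**Lemma A.3.** *Let $E\in S$ and $\varepsilon,M>0$. Suppose that $j=j(N)$ satisfies $\lambda_j\to E$ and*
$$
|\{k\ne j:|\lambda_k-\lambda_j|\le r\}|\le MNr\qquad\text{for all }r>0. \tag{A.4}
$$
*Then $P_{\lceil(s+\varepsilon)N\rceil}(j,j)\to1$.*

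*Proof.* Write $V(E)=3\delta>0$. Choose a finite union $J\subset S$ of compact intervals whose interior contains $\{x\in[-R,R]:V(x)\ge\delta\}$. Let $Q_N^0$ be a monic polynomial whose zeros are the levels in $J$, together with points of $\operatorname{supp}(\sigma\mathbf 1_{\mathbb R\setminus J})$. Choose the latter so that the normalized counting measure converges to $\sigma$.

The polynomial $q_N(z)=Q_N^0(z)/(z-\lambda_j)$ has degree $sN+o(N)$ and vanishes at the other levels in $J$. By (A.1), it is at most $e^{N(\ell+\delta+o(1))}$ in modulus at the levels outside $J$.

Take $r>0$ with $Mr<\delta$ and $[E-2r,E+2r]\subset\operatorname{int}J$. For large $N$, every zero $\zeta$ of $q_N$ within distance $r$ of $\lambda_j$ is a level. So (A.4) gives
$$
\sum_\zeta\log_+\frac r{|\lambda_j-\zeta|}\le\int_0^rMNu\,\frac{du}u=MNr.
$$
Consequently
$$
\liminf_{N\to\infty}\frac1N\log|q_N(\lambda_j)|\ge\int\log\max(|E-x|,r)\,\sigma(x)\,dx-Mr\ge\ell+2\delta.
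$$
The vector $(\sqrt{w_k}\,q_N(\lambda_k))_k$, divided by its $j$th entry, is therefore exponentially close to the $j$th coordinate vector. ∎

### A.3. Identification of the limit

Put $g(x)=1/(\pi(1+x^2))$. If $A\ge0$ is an $N\times N$ matrix determined by the levels, then integrating over $U$ gives
$$
|\Omega|\,\mathbb E\sum_ig(x_i)A(i,i)\le\frac1N\,\mathbb E\operatorname{Tr}A. \tag{A.5}
$$
In particular $\Sigma_N=\sum_i(1+x_i^2)^{-1}$ is tight. For $F\in\mathcal D$ write $F_N=(F(x_i))_i$. Then
$$
\sum_{|x_i|\ge L}|F(x_i)|^2\le CL^{-2}\Sigma_N. \tag{A.6}
$$

**Step 1: Band-limited vectors are almost in the range.** We claim that, for $F\in\mathcal D$ and $\varepsilon>0$,
$$
\mathbf 1\{F\in\mathcal B_{\sigma(U)}\}\,\big\|(I-P_{\lceil(s+\varepsilon)N\rceil})F_N\big\|\to0\quad\text{in probability}. \tag{A.7}
$$
Realize the spectra for all $N$ on one probability space, independently of $U$. Every subsequence has a further subsequence along which, almost surely, the levels eventually lie in $[-R,R]$ and their empirical measures converge. It suffices to argue along such a subsequence.

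On the event $\{U\notin S\}$, Lemma A.2 bounds the square of the left side of (A.7) by $o(1)\Sigma_N$ almost surely.

For the event $\{U\in S\}$, fix $L,\eta,M>0$. Let $\mathcal A_N$ be the event that

- $|\{k:|\lambda_k-U|\le r\}|\le MNr$ for all $r>0$, and
- every $x_i\in[-L,L]$ is at distance at least $\eta$ from all other rescaled levels.

The first condition fails with probability at most $C/M$, by the weak type inequality for the Hardy–Littlewood maximal function. The second holds with probability close to one for small $\eta$ and large $N$, because $\Lambda$ is simple.

On $\mathcal A_N$ there are at most $ML$ points in $[-L,L]$, and each satisfies (A.4) with constant $M(1+L/\eta)$. Apply Lemma A.3 to the one with the smallest diagonal entry. It follows that, on $\mathcal A_N\cap\{U\in S\}$, the part of $F_N$ supported in $[-L,L]$ is within $o(1)$ of the range of the projection. Together with (A.6), this proves (A.7).

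Since $\mathcal D$ is countable, a diagonal argument gives $n'\ge n$ with $n'/N\to s$ such that (A.7) holds with $P_{n'}$ for all $F\in\mathcal D$. The matrix $P_{n'}-P_n$ is nonnegative and has trace $o(N)$. By (A.5), its diagonal entries with fixed labels tend to zero in probability. By positivity, so do its other entries with fixed labels. We may therefore assume that $n=n'$.

**Step 2: Every limit dominates $\Pi$.** The entries of $P_n$ are bounded, so the triples in the theorem are tight. Let $(U,\Lambda/\rho(U),P)$ be a subsequential limit, and denote the points of $\Lambda/\rho(U)$ again by $x_i$. All finite principal submatrices of $P$ lie between $0$ and $I$. Hence $P$ is an operator with $0\le P\le I$.

The law of $U$ does not depend on $N$, and a measurable function of $U$ can be approximated in probability by continuous ones. So the convergence holds jointly with the indicator in (A.7).

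Let $F_N^{(m)}$ be $F_N$ truncated to the labels $|i|\le m$. Then
$$
\big\langle F_N^{(m)},(I-P_n)F_N^{(m)}\big\rangle^{1/2}\le\|(I-P_n)F_N\|+\|F_N-F_N^{(m)}\|.
$$
Let $N\to\infty$ and then $m\to\infty$, using (A.6) and (A.7). We find that, almost surely, $\langle F,(I-P)F\rangle=0$ for all $F\in\mathcal D\cap\mathcal B_{\sigma(U)}$. Thus $PF=F$ for these $F$.

Restricting $\mathcal B_{\sigma(U)}$ to $\Lambda/\rho(U)$ is the same as restricting $\mathcal B_{\theta_s(U)}$ to $\Lambda$. With $\Pi=\Pi_{\theta_s(U)}$ we obtain $P\Pi=\Pi$, and so
$$
P-\Pi=(I-\Pi)P(I-\Pi)\ge0.
$$

**Step 3: Compare traces.** By (A.5), Fatou's lemma and Lemma 2.1,
$$
s\ge|\Omega|\,\mathbb E\sum_ig(x_i)P(i,i)\ge|\Omega|\,\mathbb E\sum_ig(x_i)\Pi(i,i)=\int_\Omega\rho(E)\,d(\theta_s(E))\,dE\ge\int_\Omega\sigma=s.
$$
All of these are therefore equalities. The nonnegative matrix $P-\Pi$ has zero diagonal, so it vanishes. Equality in the last step gives $d(\theta_s(E))=\theta_s(E)$ almost everywhere. ∎

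## Appendix B. The limiting curve and its shape: Proofs of Theorems 3.1 and 3.2

### B.1. Proof of Theorem 3.1

We have $0\le c_N\le1$ and $c_N(0)=0$. The function $c_N$ is even because the matrices $P_n$ are real.

Suppose $\|H\|\le R$. In the Lanczos basis, the commutator of $H$ with $\operatorname{diag}(0,1,2,\dots)$ has two nonzero diagonals, whose entries are bounded by $R$. Hence $|c_N'|\le2R$, and
$$
\|\phi_L*c_N-c_N\|_\infty\le\int\phi_L(u)\min(1,2R|u|)\,du\to0\qquad(L\to\infty), \tag{B.1}
$$
uniformly in $N$. It is therefore enough to study $\phi_L*c_N(\tau)$ for fixed $L$ and $\tau$.

Fix $M>0$ and $s$. Put $n=\lceil sN\rceil$ and $\xi_j=N(\lambda_j-E)$, and define
$$
Y_N(s,E)=\frac N{LM}\int_0^M\Big\|(I-P_n)\big(\sqrt{w_j}\,e^{-i\tau\xi_j}\mathbf 1_{[u,u+L]}(\xi_j)\big)_j\Big\|^2du.
$$
For each $u$, the set of $E$ for which $\xi_j$ and $\xi_k$ both lie in $[u,u+L]$ has measure $(L/N)\,\widehat\phi_L(N(\lambda_j-\lambda_k))$. Expanding the quadratic form gives the exact identity
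$$
\phi_L*c_N(\tau)=\int_0^1\!\!\int_{\mathbb R}Y_N(s,E)\,dE\,ds. \tag{B.2}
$$

Let $Z_N(E)$ be defined like $Y_N$, with $I$ in place of $I-P_n$. Then $0\le Y_N\le Z_N$ and $\int_{\mathbb R}Z_N=1$. For each fixed label, $Nw_j\to\bar w(U)$ in probability. So $Z_N(U)$ converges in law to a variable of mean $|\Omega|^{-1}\int\bar w\rho=|\Omega|^{-1}$. Since $\mathbb EZ_N(U)\le|\Omega|^{-1}$, Fatou's lemma shows that the means converge. Hence $Z_N(U)$ is uniformly integrable, and $\mathbb E\int_{\mathbb R\setminus\Omega}Z_N\to0$.

By Theorem 2.2, $Y_N(s,U)$ converges in law, jointly with $U$, to
$$
Y=\frac{\bar w(U)}{LM}\int_0^M\big\|(I-\Pi_{\theta_s(U)})\big(e^{-i\tau x}\mathbf 1_{[u,u+L]}(x)\big)_{x\in\Lambda/\rho(U)}\big\|^2du.
$$
Given $U=E$, the integrand is stationary in $u$, and the mean of $Y$ is
$$
y(s,E)=\bar w(E)\rho(E)\,\mathcal E_{L\rho(E)}\big(\theta_s(E),\tau/\rho(E)\big).
$$
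Let $\tilde c$ be the right side of (3.2). Since $\mathcal E_L=\phi_L*\mathcal E$, we have $\iint y=\phi_L*\tilde c(\tau)$. Uniform integrability, (B.2) and dominated convergence in $s$ now give
$$
\mathbb E\,\phi_L*c_N(\tau)\to\phi_L*\tilde c(\tau).
$$
The event $\|H\|>R$ has vanishing probability. So (B.1) shows that $\mathbb Ec_N$ converges pointwise to the $2R$-Lipschitz function $c=\lim_{L\to\infty}\phi_L*\tilde c$, which equals $\tilde c$ almost everywhere.

The same uniform integrability gives
$$
\limsup_{N\to\infty}\ \mathbb E\Big|\int_{\mathbb R}Y_N(s,E)\,dE-\int_\Omega y(s,E)\,dE\Big|\le|\Omega|\,\mathbb E|Y-y(s,U)|.
$$
The left side does not depend on $M$. If $\Lambda$ is ergodic, the right side tends to zero as $M\to\infty$, by the $L^1$ ergodic theorem. Then (B.1) and (B.2) give $c_N(\tau)\to c(\tau)$ in probability. In both cases the Lipschitz bound makes the convergence locally uniform. ∎

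### B.2. Proof of Theorem 3.2

**The plateau.** By (3.3),
$$
\phi_L*(c_\infty-c)(\tau)=\int(1-|r|/L)_+\,e^{i\tau r}\,G(dr).
$$
This tends to zero as $\tau\to\infty$, by the Riemann–Lebesgue lemma. Since $\phi_L*c\to c$ uniformly as $L\to\infty$, part (3) follows.

**The peak.** By (3.4), $|G|([-\delta,\delta])$ is $o(\delta^{2m+1})$ as $\delta\downarrow0$, and it is $O(\delta^{2m+1})$ for all $\delta>0$. A dyadic decomposition then shows that, for every Schwartz function $f$,
$$
T^{2m+1}\int|f(Tr)|\,|G|(dr)\to0\qquad(T\to\infty).
$$
The Fourier transform of $\tau^{2p}e^{-\tau^2/2T^2}$ is $T^{2p+1}f_p(Tr)$ for a Schwartz function $f_p$. So, for every even polynomial $q$ of degree at most $2m$,
$$
\int q(\tau)\big(c_\infty-c(\tau)\big)e^{-\tau^2/2T^2}\,d\tau\to0. \tag{B.3}
$$
Suppose that $c-c_\infty$ changes sign at most $m$ times on $(0,\infty)$. Then some product $q(\tau)=\prod_i(\tau_i^2-\tau^2)$, with at most $m$ factors, satisfies $q\cdot(c_\infty-c)\ge0$. Monotone convergence in (B.3) gives $c\equiv c_\infty$. This contradicts $c(0)=0<c_\infty$, and part (2) follows.

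**The ramp.** We have $\mathcal E(1,\cdot)=0$ by Lemma 2.1. We also have $\mathcal E(\theta,k)=0$ for $|k|<\pi\theta$. Indeed, take $F=e^{-ikx}(\mathbf 1_{[0,L]}*\chi)$, where $\chi\in\mathcal B_{\theta-|k|/\pi}$ has integral one. This gives $\mathcal E_L(\theta,k)=O(1/L)$.

Put $h_\theta=1-\mathcal E(\theta,\cdot)$. Then, for almost every $\tau>0$,
$$
c_0(\tau)-c(\tau)=\iint_{\theta_s(E)<1,\ \pi\sigma_s(E)<\tau}\bar w\rho\ h_{\theta_s(E)}\big(\tau/\rho(E)\big)\,dE\,ds\ge0. \tag{B.4}
$$
The function $c_0$ is nondecreasing and left continuous, so $c\le c_0$ on all of $(0,\infty)$.

We first bound the region of integration. Let $\mathfrak g$ be the Green function of $\mathbb C\setminus[-R,R]$ with pole at infinity. The function $V_s-s\mathfrak g$ is harmonic off $[-R,R]$, including at infinity, and nonnegative on $[-R,R]$. Hence it is nonnegative everywhere. At $E\notin S_s$ both terms vanish. Comparing normal derivatives by (A.2) gives, for almost every such $E$,
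$$
\pi\sigma_s(E)\ge\frac s{\sqrt{R^2-E^2}}\ge\frac sR.
$$
So $s\le R\tau$ almost everywhere in the region of (B.4).

Next we bound the integrand on average. Suppose $d(\theta)=\theta$, and let $t_L=\sum_{x\in\Lambda\cap[0,L]}\Pi_\theta(x,x)$. The compression of $\Pi_\theta$ to $[0,L]$ has norm at most $\min(1,t_L)$. Thus
$$
\|\Pi_\theta\mathbf 1_{[0,L]}\|^2\le n_L\min(1,t_L)\le Lt_L+|n_L-L|.
$$
Taking expectations and dividing by $L$ gives
$$
\int\phi_L(k)h_\theta(k)\,dk=1-\mathcal E_L(\theta,0)\le\theta L+\delta_L.
$$
Let $k_0>\pi\theta$, $0<\eta<1$ and $L=\eta/k_0$. On $[-k_0,k_0]$ we have $\phi_L\ge(1-\eta^2)L/2\pi$. Since $0\le h_\theta\le1$ and $h_\theta=1$ on $(-\pi\theta,\pi\theta)$, we obtain
$$
\frac1{k_0}\int_{\pi\theta}^{k_0}h_\theta(k)\,dk\le\eta^2+\frac\pi\eta\,\delta_{\eta/k_0}.
$$
So the left side is at most some $\epsilon(k_0)\le1$, independent of $\theta$, with $\epsilon(k_0)\to0$ as $k_0\downarrow0$.

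By Theorem 2.2 this bound applies to almost every $\theta_s(E)$. Integrating (B.4) gives
$$
\int_0^\tau(c_0-c)\le R\tau^2\int_\Omega\bar w\rho\ \epsilon\big(\tau/\rho(E)\big)\,dE=o(\tau^2).
$$
Finally, $c_0$ is nondecreasing and $c$ is $2R$-Lipschitz. Therefore, for every $\eta>0$,
$$
c_0(\tau)-c(\tau)\le\frac1{\eta\tau}\int_\tau^{(1+\eta)\tau}(c_0-c)+2R\eta\tau=o(\tau)+2R\eta\tau.
$$
This proves part (1). ∎

## Appendix C. Two-point structure for $\mathrm{Sine}_\beta$: Proof of Theorem 4.3

**Step 1: The circular ensemble.** Scale the circular $\beta$-ensemble with $n$ points to $[-n/2,n/2)$. Its density is
$$
\frac1{n^n\mathcal Z_n}\prod_{j<k}\big|e^{2\pi ix_j/n}-e^{2\pi ix_k/n}\big|^\beta,\qquad
\mathcal Z_n=\frac{\Gamma(1+\beta n/2)}{\Gamma(1+\beta/2)^n}.
$$
It converges in law to $\mathrm{Sine}_\beta$, also when $\beta=0$. Let $\mathbb E'$ denote expectation for the ensemble with $n-2$ points $x_i'$ on the same circle. Put
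$$
\chi(x)=\prod_i\big(e^{2\pi ix/n}-e^{2\pi ix_i'/n}\big),\qquad
D_n(r)=\frac n\pi\Big|\sin\frac{\pi r}n\Big|,\qquad
a_n=\frac{n-1}n\Big(\frac{2\pi}n\Big)^\beta\frac{\mathcal Z_{n-2}}{\mathcal Z_n}.
$$
Separating two points in the density gives, for bounded $f$,
$$
\mathbb E\sum_{j\ne k}f\big(x_j,x_k;\{x_i\}_{i\ne j,k}\big)=\iint D_n(x-y)^\beta\,a_n\,\mathbb E'\Big[|\chi(x)|^\beta|\chi(y)|^\beta f\big(x,y;\{x_i'\}\big)\Big]dx\,dy. \tag{C.1}
$$
Stirling's formula gives $a_n=O(n^{-2\beta})$. The Morris integral [13, Chapter 4] gives
$$
\mathbb E'|\chi(x)|^{2\beta}=\prod_{j=0}^{n-3}\frac{\Gamma(1+j\beta/2)\,\Gamma(1+2\beta+j\beta/2)}{\Gamma(1+\beta+j\beta/2)^2}=O(n^{2\beta}),
$$
since the $j$th factor is $1+2\beta/j+O(j^{-2})$. By the Cauchy–Schwarz inequality,
$$
a_n\,\mathbb E'|\chi(x)\chi(y)|^\beta\le C_\beta. \tag{C.2}
$$
Since $D_n(r)\le|r|$, the number of points in a fixed interval has a second moment bounded in $n$. Passing to the limit by Fatou's lemma also gives
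$$
\alpha(dr)\le C_\beta|r|^\beta\,dr. \tag{C.3}
$$

**Step 2: Positive definiteness.** Let $\mathcal C$ be the set of signed measures $|x-y|^\beta\Phi(x,y)\,dx\,dy$ such that $|\Phi|\le C_\beta$ and
$$
\iint\overline{u(x)}\,\Phi(x,y)\,u(y)\,dx\,dy\ge0\qquad\text{for all }u\in C_c(\mathbb R).
$$
The set of such $\Phi$ is weak-$*$ compact in $L^\infty$, so $\mathcal C$ is closed under vague convergence.

Let $\mathbf f$ be continuous with compact support, and let $f\in C_c(\mathbb R^2)$. By Lemma 4.1, (C.1) and (C.2),
$$
\mathbb E\sum_{j\ne k}f(x_j,x_k)A^{\mathbf f}(j,k)=\iint f(x,y)\,D_n(x-y)^\beta\,\Phi_n(x,y)\,dx\,dy,
$$
where $\Phi_n$ is positive definite, does not depend on $f$, and satisfies $|\Phi_n|\le C_\beta$.

The sum on the left is a continuous function of the configuration. The rows of $A^{\mathbf f}$ have norm at most one, so the sum is bounded by $Cp^{3/2}$, where $p$ is the number of points in a fixed interval. It is therefore uniformly integrable. Since $D_n(r)\to|r|$ locally uniformly, we conclude that for $\mathrm{Sine}_\beta$
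$$
\mathbb E\sum_{j\ne k}A^{\mathbf f}(j,k)\,\delta_{(x_j,x_k)}\in\mathcal C.
$$

Now let $F_1,F_2,\dots$ enumerate $\mathcal D\cap\mathcal B_\theta$. Take $\mathbf f$ to be $M(F_1,\dots,F_m)^T$ multiplied by a continuous cutoff. Remove the cutoff, then let $M\to\infty$, then let $m\to\infty$. The entries of $A^{\mathbf f}$ are bounded by one and converge to those of $\Pi_\theta$. By dominated convergence,
$$
\mathbb E\sum_{x\ne y}\Pi_\theta(x,y)\,\delta_{(x,y)}\in\mathcal C.
$$
In the coordinates $(x,r)=(x,y-x)$, this measure is $dx\,\gamma_\theta(dr)$ by stationarity. Hence $\gamma_\theta(dr)=|r|^\beta\Psi_\theta(r)\,dr$, where $|\Psi_\theta|\le C_\beta$ and $\Psi_\theta$ is positive definite in the integral sense. By Bochner's theorem for bounded measurable functions, $\Psi_\theta$ has a continuous positive definite version.

**Step 3: Conclusion.** Substituting in (3.3) gives $G(dr)=|r|^\beta\Psi(r)\,dr$ with
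$$
\Psi(r)=\int_0^1\!\!\int_\Omega\bar w(E)\,\rho(E)^{2+\beta}\,\Psi_{\theta_s(E)}\big(\rho(E)r\big)\,dE\,ds.
$$
This function is continuous and positive definite. If $\Psi(0)=0$, then $\Psi\equiv0$ and $c\equiv c_\infty$, which contradicts $c(0)=0$. So $\Psi(0)>0$.

The convergence $c(\tau)\to c_\infty$ and part (2) follow from (C.3) and Theorem 3.2, with $m=\lceil\beta/2\rceil-1$ in part (2). For $\beta=0$, Bochner's theorem gives $c_\infty-c=\widehat\Psi\ge0$, which is part (1). Finally,
$$
T^\beta\int\big(c_\infty-c(\tau)\big)e^{-\tau^2/2T^2}\,d\tau=\sqrt{2\pi}\int|u|^\beta e^{-u^2/2}\,\Psi(u/T)\,du\ \longrightarrow\ \sqrt{2\pi}\,\Psi(0)\int|u|^\beta e^{-u^2/2}\,du,
$$
which proves part (3). ∎
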